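\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\var}{Var}
\numberwithin{equation}{section}

\begin{document}
\title{The minimum number of graph packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Graph packing, Bollob\'as--Eldridge--Catlin conjecture, clique factors, random permutations, entropy}

\begin{abstract}
We prove a counting version of the Bollob\'as--Eldridge--Catlin conjecture in asymptotic form. If two graphs on $n$ vertices have maximum degrees $\Delta_1\le\Delta_2$ with $(\Delta_1+1)(\Delta_2+1)\le(1-\ep)n$, then a random permutation packs them with probability at least $e^{-o(n)}\prod_{j\le\Delta_1}(1-j\Delta_2/n)^{n/(\Delta_1+1)}$. Disjoint unions of cliques attain this bound. As an application, the Cuckler--Kahn bound on the number of perfect matchings in dense graphs is extended to clique factors.
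\end{abstract}

\maketitle

\section{Introduction}
\subsection{An example: triangle factors}
Let $F$ be a graph on $n$ vertices with minimum degree at least $\delta n$. If $n$ is even and $\delta\ge1/2$, then $F$ has a perfect matching. Cuckler and Kahn \cite{ck} determined how many it must have: $F$ contains at least a fraction $\delta^{n/2}e^{-o(n)}$ of the perfect matchings of the complete graph. Random graphs show that this is best possible.

Now replace perfect matchings by triangle factors. These exist when $3\mid n$ and $\delta\ge2/3$, by the Corr\'adi--Hajnal theorem, which Hajnal and Szemer\'edi \cite{hs} extended to all cliques. Allen et al.~\cite{abc} showed that $F$ then contains at least a fraction $c^n$ of all triangle factors, for some $c>0$. Pham, Sah, Sawhney and Simkin \cite{psss} proved the corresponding statement for larger cliques. These arguments do not identify the best constant $c$. Random graphs are no longer a guide to it: they contain a fraction of about $\delta^n$, whereas the balanced complete $q$-partite graph, with $\delta=1-1/q$, contains only a fraction
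\begin{equation}\label{tri}
\bigl(\delta(2\delta-1)\bigr)^{n/3}e^{o(n)}\,.
\end{equation}
We will see that \eqref{tri} is a lower bound for every $F$ and every fixed $\delta>2/3$. This is a special case of a theorem about arbitrary spanning subgraphs, whose degrees may grow with $n$.

\subsection{The packing problem}
Let $G$ and $H$ be graphs on $n$ vertices, with maximum degrees at most $\Delta_1$ and $\Delta_2$. A bijection $\pi:V(G)\to V(H)$ is a \emph{packing} if it sends no edge of $G$ to an edge of $H$. Equivalently, $\pi$ embeds $G$ in the complement of $H$. Let $P(G,H)$ be the number of packings divided by $n!$.

Bollob\'as and Eldridge \cite{be} and Catlin \cite{catlin} conjectured that $P(G,H)>0$ whenever
\[
(\Delta_1+1)(\Delta_2+1)\le n+1\,.
\]
Sauer and Spencer \cite{ss} proved that $2\Delta_1\Delta_2<n$ suffices. Kaul, Kostochka and Yu \cite{kky} proved the conjecture for large degrees with $0.6n+1$ in place of $n+1$, and Kun \cite{kun} announced that $(1-\ep)n$ suffices for large degrees. Recently Kim and Liu \cite{kl} proved it with $(1-\ep)n$ for all degrees and all large $n$. The exact conjecture is also known for large $n$ when one of the degrees is bounded \cite{kl,ly}.

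Our aim is to find how small $P(G,H)$ can be in this range. Lower bounds of the form $c^n$ follow from the local lemma for permutations \cite{ls} when $\Delta_1\Delta_2/n$ is small. For bounded $\Delta_1$ they follow from the spread measures of Allen, B\"ottcher, Kohayakawa and Neve \cite{abkn} below the Sauer--Spencer threshold. As far as we know, the optimal exponential rate has not been determined before, even for triangle factors.

\subsection{The main result}
For an integer $\Delta\ge0$ and a real $\beta\ge0$ with $\Delta\beta<1$, put
\[
\Phi(\Delta,\beta):=\frac1{\Delta+1}\sum_{j=0}^{\Delta}\log(1-j\beta)\,.
\]
\begin{thm}\label{main}
Fix $\ep>0$, and let $\Delta_1\le\Delta_2$ be nonnegative integers, possibly depending on $n$, such that $(\Delta_1+1)(\Delta_2+1)\le(1-\ep)n$. Any two graphs $G$ and $H$ on $n$ vertices with maximum degrees at most $\Delta_1$ and $\Delta_2$ satisfy
\begin{equation}\label{mainbd}
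\frac1n\log P(G,H)\ge\Phi(\Delta_1,\Delta_2/n)-o(1)
\end{equation}
as $n\to\infty$, where the error term depends only on $\ep$ and $n$. Moreover, if $\Delta_2=o(n)$, or if $\Delta_2+1$ divides $n$, then equality holds up to $o(1)$ for a pair of disjoint unions of cliques.
\end{thm}
The bound \eqref{mainbd} contains the asymptotic existence theorem of Kim and Liu, which is not used in the proof. It combines the following two results, which have different proofs.
\begin{thm}\label{large}
For each $\ep>0$ there is $D$ such that if $\Delta_1,\Delta_2\ge D$ and $c:=\Delta_1\Delta_2/n\le1-\ep$, then
\[
\frac1n\log P(G,H)\ge\int_0^1\log(1-ct)\,dt-\ep\,.
\]
\end{thm}
\begin{thm}\label{bounded}
For each $\Delta$ and $\ep>0$ there is $n_0$ with the following property. If $n\ge n_0$, $G$ has maximum degree at most $\Delta$, $H$ has maximum degree at most $\beta n$, and $(\Delta+1)\beta\le1-\ep$, then
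\[
\frac1n\log P(G,H)\ge\Phi(\Delta,\beta)-\ep\,.
\]
\end{thm}
The integral in Theorem \ref{large} tends to $-1$ as $c\to1$. So for large degrees the minimum of $P(G,H)$ is still about $e^{-n}$ just before packings cease to be guaranteed.

\subsection{Application to clique factors}
Apply Theorem \ref{bounded} with $G$ a disjoint union of copies of $K_r$ and $H$ the complement of $F$. This gives the result promised above.
\begin{cor}\label{factors}
Fix $r\ge2$ and $\delta>1-1/r$. If $r\mid n$, then any graph $F$ on $n$ vertices with minimum degree at least $\delta n$ has at least
\[
e^{-o(n)}\,\frac{n!}{(n/r)!\,(r!)^{n/r}}\prod_{j=1}^{r-1}\bigl(1-j(1-\delta)\bigr)^{n/r}
\]
$K_r$-factors.
\end{cor}
When $\delta=1-1/q$ for an integer $q$, the balanced complete $q$-partite graph attains this bound (see Section \ref{last}). As $\delta$ decreases to $1-1/r$, the bound approaches, on the exponential scale, the number $((n/r)!)^{r-1}$ of $K_r$-factors in the balanced complete $r$-partite graph. Unlike the results of \cite{abc,ck,psss}, the corollary does not cover the endpoint $\delta=1-1/r$.

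\subsection{Spin systems with prescribed marginals}
Theorem \ref{bounded} rests on an inequality that has no error term. Let $S$ be a finite set with a probability measure $\mu$ of full support, and write $\av{f}:=\sum_i\mu(i)f(i)$. Let $\beta>0$, and let $W:S\times S\to[0,1]$ be symmetric with
\[
\av{W(i,\cdot)}\ge1-\beta\quad\text{for all }i\in S\,.
\]
Let $G$ be a graph on a finite set $V$, with degrees $d_u\le\Delta$. Give each vertex a \emph{list} $\ell_u:S\to[0,1]$, and call $z_u:=\av{\ell_u}$ its \emph{mass}. For $\sigma\in S^V$, let
\[
w(\sigma):=\prod_{u\in V}\mu(\sigma_u)\ell_u(\sigma_u)\prod_{uv\in E(G)}W(\sigma_u,\sigma_v)\,.
\]
\begin{thm}\label{spin}
Suppose that $z_u\ge(d_u+1)\beta$ for every $u$. Then there is a random $\sigma\in S^V$, with law $Q$, that has the following properties.
\begin{itemize}
\item[(a)] For all $u$ and $i$, $\pp(\sigma_u=i)=p_u(i):=\mu(i)\ell_u(i)/z_u$.
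\item[(b)] We have
\[
\ee\log\frac{w(\sigma)}{Q(\sigma)}\ge\Theta:=\sum_{u\in V}\frac1{d_u+1}\sum_{j=0}^{d_u}\log(z_u-j\beta)\,.
\]
\item[(c)] For all $U\subseteq V$ and $i\in S$, $\var|\{u\in U:\sigma_u=i\}|\le C_\Delta|U|$, where $C_\Delta$ depends only on $\Delta$.
\end{itemize}
\end{thm}
Two earlier results on colourings are closely related. One is that cliques minimize the number of proper colourings among regular graphs, which can be proved by colouring greedily in a random order (see \cite{zhao}). The other, due to Cambie, Cames van Batenburg, Davies and Kang \cite{ccdk}, is that lists of size $\Delta+1$ always admit a random colouring with uniform marginals. Theorem \ref{spin} obtains the entropy of the first result and the marginals of the second simultaneously, for a general kernel.

\subsection{Open problems}
The following questions are not answered here.
\begin{enumerate}
\item Does Corollary \ref{factors} hold at $\delta=1-1/r$?
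\item What is the optimal rate in Theorem \ref{bounded} when $\Delta\ge2$ and $1/\beta$ is not an integer?
\item What is the true order of the error in \eqref{mainbd}? Our use of regularity lemmas gives very weak bounds.
\end{enumerate}

\section{Proof sketch}
We call the vertices of $H$ \emph{sites}, and write $\beta=\Delta_2/n$. Suppose first that a site may be used more than once. Place the vertices of $G$ in a random order. A vertex with $j$ earlier neighbours has at least $(1-j\beta)n$ permissible sites, and for a vertex of degree $\Delta_1$ the number $j$ is uniform on $\{0,\dots,\Delta_1\}$. This produces the rate $\Phi$. The task is to show that using each site exactly once costs no more than the obvious factor $n!/n^n$.

For large degrees, we split the vertices and the sites into $T$ batches and match them batch by batch. At time $t\in[0,1]$, the bipartite graph of permissible pairs has relative minimum degree about $1-ct$. Once $ct>1/2$, this does not even guarantee a perfect matching. However, the number of forbidden pairs between a set $U$ of vertices and a set $Y$ of sites is at most
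\[
\sum_{v\text{ placed}}|N_G(v)\cap U|\,|N_H(\pi(v))\cap Y|\,.
\]
Although there are $2^n$ sets $U$, the functions $v\mapsto|N_G(v)\cap U|/\Delta_1$ have only $e^{o(n)}$ essentially different values, and the same holds for $H$. A union bound can therefore keep all these sums near their means at once. The permissible pairs then have density about $1-ct$ or more in every large rectangle, which yields the required number of matchings.

For bounded degree, we use the weak regularity lemma to replace $H$ by a kernel on boundedly many classes of sites. We must then count assignments of vertices to classes that fill each class correctly, and this is what Theorem \ref{spin} does. To prove that theorem, we bias the greedy process by an external field $a_u$ at each vertex. A vertex may choose only spins at which its field exceeds a level, and the level falls while the vertex waits for its turn. Moving before its neighbours brings the vertex a gain, and being preceded by one of them causes a loss. The condition $z_u\ge(d_u+1)\beta$ ensures that the expected gain covers the expected loss. Brouwer's theorem then supplies fields that give the right marginals.

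In both cases we obtain many bijections with few conflicts. The conflicts are removed by short exchanges, as in \cite{kky,ss}, at a small cost in the count.

\section{Proof of Theorem \ref{spin}}
We may assume that $\Delta\ge1$, and that $W$ and the lists are strictly positive. Indeed, replacing them by their maxima with a small positive number preserves the hypotheses. Conclusions (a) and (c) pass to subsequential limits, and so does (b), because $\sum_\sigma Q\log(w/Q)$ is upper semicontinuous in $(Q,w)$.

Fix fields $a_u:S\to\rr$ for $u\in V$, and let $(t_u)_{u\in V}$ be independent exponential variables of mean one. Vertex $u$ \emph{waits} until time $t_u$ and then receives its spin. While waiting, it carries a current list $\ell$ and a \emph{level} $y\le\max a_u$, which start at $\ell_u$ and $\max a_u$. Define
\[
z:=\av{\ell}\,,\qquad x:=\av{\ell\,1_{\{a_u>y\}}}\,,\qquad A:=\frac{\av{\ell\min(a_u,y)}}{z}\,.
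\]
For fixed $\ell$, the quantity $A$ is a continuous, strictly increasing, piecewise linear function of $y\in(-\infty,\max a_u]$. Its slope is $x/z$, and it is unbounded below. The process has three rules.
\begin{enumerate}
\item The level of a waiting vertex falls continuously, in such a way that $A$ decreases at unit speed between changes of the list.
\item At time $t_u$, we set $\sigma_u=i$ with probability $\mu(i)\ell(i)1_{\{a_u(i)>y\}}/x$.
\item Each waiting neighbour of $u$ then multiplies its list by $W(\sigma_u,\cdot)$, and rescales it so that the mass has dropped by exactly $\beta$. Its level does not change.
\end{enumerate}
Since $\av{\ell\,(1-W(\sigma_u,\cdot))}\le\beta$, the rescaling factor is at most one. A waiting vertex with $d$ waiting neighbours always has mass at least $(d+1)\beta$, so the lists stay positive.

Let $\ell_u^*$, $z_u^*$, $x_u^*$ and $y_u^*$ be the values for $u$ at time $t_u$. Let $Q_a$ be the law of $\sigma$, and let $m_u^a$ be the law of $\sigma_u$. The number of neighbours that precede $u$ is uniform on $\{0,\dots,d_u\}$, and therefore
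\begin{equation}\label{theta}
\sum_u\ee\log z_u^*=\Theta\,.
\end{equation}
We write $p\cdot a$ for $\sum_ip(i)a(i)$.

\begin{lmm}\label{submart}
For each $u$, $\ee(y_u^*+t_u)\ge p_u\cdot a_u$.
\end{lmm}
\begin{proof}
Let $M(t):=A(t)+t$ for $t<t_u$, where $A$ refers to the vertex $u$, and let $M(t):=y_u^*+t_u$ for $t\ge t_u$. Then $M(0)=p_u\cdot a_u$. The process $M$ is constant except at the times, at most $d_u+1$ in number, when $u$ or a neighbour of $u$ receives a spin.

Consider such a time $\tau\le t_u$, and condition on $\tau$ and on the evolution before $\tau$. Suppose that $u$ has $d$ waiting neighbours just before $\tau$. By symmetry, the vertex that moves is uniformly distributed among $u$ and these $d$ neighbours. Consider the gap
\[
g:=y-A=\frac{\av{\ell\,(y-a_u)_+}}{z}\,,
\]
which lies between $0$ and $\max a_u-\min a_u$. If $u$ moves, then $M$ increases by $g$. If a neighbour moves, then $\ell$ decreases pointwise and $z$ becomes $z-\beta$, so the new gap is at most $gz/(z-\beta)$. In that case $M$ decreases by at most
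\[
\frac{g\beta}{z-\beta}\le\frac gd\,.
\]
So each jump of $M$ is bounded and has nonnegative conditional mean.
\end{proof}

\begin{lmm}\label{entropy}
For every choice of the fields,
\[
\ee\log\frac{w(\sigma)}{Q_a(\sigma)}\ge\Theta+\sum_u(p_u-m_u^a)\cdot a_u\,.
\]
\end{lmm}
\begin{proof}
Once $\sigma$ and distinct times $t=(t_u)$ are specified, rules (1) and (3) determine all lists and levels. The pair $(\sigma,t)$ has density
\begin{equation}\label{joint}
\prod_ue^{-t_u}\,\frac{\mu(\sigma_u)\ell_u^*(\sigma_u)1_{\{a_u(\sigma_u)>y_u^*\}}}{x_u^*}\,.
\end{equation}
Fix $\sigma$. We claim that the map $t\mapsto y^*$ is injective. Given $t\ne t'$, let $\tau$ be the first time at which the two schedules differ, say $\tau=t_u<t'_u$. The level of $u$ at time $\tau$ is the same under both schedules. Under $t'$ it goes on falling, so $y_u^*(t')<y_u^*(t)$. This proves the claim.

On the set of $t$ with a given ordering, the map is piecewise linear and triangular, with $\partial y_u^*/\partial t_u=-z_u^*/x_u^*$ almost everywhere. Hence $(\sigma,y^*)$ has a density $\varrho$, which vanishes unless $y_u^*<a_u(\sigma_u)$ for all $u$. Almost surely,
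\begin{equation}\label{dens}
\varrho(\sigma,y^*)=\prod_u\frac{e^{-t_u}\mu(\sigma_u)\ell_u^*(\sigma_u)}{z_u^*}\le w(\sigma)\prod_u\frac{e^{-t_u}}{z_u^*}\,.
\end{equation}
The inequality holds because each edge contributes its factor $W$ to the list of its later endpoint.

Given $\sigma$, the function $\prod_ue^{y_u-a_u(\sigma_u)}1_{\{y_u<a_u(\sigma_u)\}}$ is a probability density in $y$. The relative entropy of $\varrho(\sigma,\cdot)/Q_a(\sigma)$ with respect to it is nonnegative, so
\[
\ee\log\frac{\varrho(\sigma,y^*)}{Q_a(\sigma)}\ge\sum_u\ee\bigl(y_u^*-a_u(\sigma_u)\bigr)\,.
\]
Together with \eqref{dens}, this gives
\[
\ee\log\frac{w(\sigma)}{Q_a(\sigma)}\ge\sum_u\ee\bigl(\log z_u^*+y_u^*+t_u-a_u(\sigma_u)\bigr)\,.
\]
Now apply \eqref{theta} and Lemma \ref{submart}.
\end{proof}

\begin{lmm}\label{local}
The law $Q_a$ depends continuously on $a$. It satisfies {\rm(c)} with a constant that does not depend on $a$.
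\end{lmm}
\begin{proof}
The probability $Q_a(\sigma)$ is the integral of \eqref{joint} over $t$. For fixed $\sigma$ and $t$, the lists do not depend on $a$, and the levels are continuous in $a$. So the integrand is continuous at $a$ unless $y_u^*\in a_u(S)$ for some $u$. For a given $a$, this happens only on a null set of $t$. The integrand is at most $\prod_ue^{-t_u}$, and continuity follows by dominated convergence.

Next, implement rule (2) with one independent uniform variable at each vertex. Suppose that no path of $k$ edges starting at $u$ has decreasing times. Then $\sigma_u$ equals the spin obtained by running the process only on the ball of radius $k$ about $u$. The probability that such a path exists is at most $\Delta^k/k!$. Disjoint balls give independent spins. So if $u$ and $v$ are at distance greater than $2k$, the covariance of $1_{\{\sigma_u=i\}}$ and $1_{\{\sigma_v=i\}}$ is at most $4\Delta^k/k!$. At most $2\Delta^{2k+2}$ vertices are at distance $2k+1$ or $2k+2$ from $u$. Summing over $k\ge0$ gives (c) with $C_\Delta=1+8\Delta^2e^{\Delta^3}$.
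\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
For $\Lambda>0$, the map $a\mapsto(\Lambda(p_u-m_u^a))_{u\in V}$ sends the cube $[-\Lambda,\Lambda]^{V\times S}$ continuously into itself. By Brouwer's theorem it has a fixed point $a$. Jensen's inequality and Lemma \ref{entropy} give
\[
0\ge\log\sum_\sigma w(\sigma)\ge\ee\log\frac{w(\sigma)}{Q_a(\sigma)}\ge\Theta+\Lambda\sum_u\|p_u-m_u^a\|_2^2\,.
\]
Thus $Q_a$ satisfies (b) and (c), and $\sum_u\|p_u-m_u^a\|_2^2\le|\Theta|/\Lambda$. Any limit point of these laws as $\Lambda\to\infty$ has all three properties.
\end{proof}

\section{Proof of Theorem \ref{large}}
We begin with a completion lemma, which is also used in the next section. A \emph{partial packing} is an injection $\psi$ from a subset of $V(G)$ into $V(H)$ that sends no edge to an edge. A site $x$ is \emph{open} for a vertex $u$ if no neighbour $v\in\dom\psi$ of $u$ has $\psi(v)\in N_H(x)$. An open site need not be unused.

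Let $u\notin\dom\psi$, and let $x$ be an unused site. A \emph{$k$-chain} for $(\psi,u,x)$ is a sequence of distinct vertices $u_1,\dots,u_k\in\dom\psi$ such that the reassignment
\[
u\mapsto\psi(u_1)\,,\quad u_1\mapsto\psi(u_2)\,,\quad\dots\,,\quad u_k\mapsto x
\]
produces a partial packing. A partial packing $\varphi$ is \emph{$(k,\alpha)$-robust} if there are at least $\alpha n^k$ $k$-chains for every triple $(\psi,u,x)$ in which $\dom\psi\supseteq\dom\varphi$ and $\psi$ differs from $\varphi$ on at most $\alpha n$ vertices of $\dom\varphi$. Let $h(s):=-s\log s-(1-s)\log(1-s)$.

\begin{lmm}\label{complete}
Let $k\in\{1,2\}$ and $0<2\kappa\le\alpha\le1$. Let $\mathcal P$ be a set of bijections $V(G)\to V(H)$, each of which restricts to a $(k,\alpha)$-robust partial packing after at most $\kappa n$ vertices are deleted. Then the number of packings is at least $|\mathcal P|\,\alpha^{\kappa n}e^{-h(\kappa)n}$.
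\end{lmm}
\begin{proof}
Some set $B$, of size $b\le\kappa n$, is the deleted set for at least $|\mathcal P|e^{-h(\kappa)n}$ members of $\mathcal P$. These have at least $|\mathcal P|e^{-h(\kappa)n}/b!$ distinct restrictions. Insert the vertices of $B$ one at a time, in a fixed order, using all unused sites and all $k$-chains. At most $kb\le\alpha n$ vertices are moved along the way, so robustness applies at each step.

When $j$ vertices remain, each current partial packing has at least $j\alpha n^k$ continuations. The new partial packing and the chain determine the old partial packing and the site, so each result arises at most $n^k$ times. The count is thus multiplied by at least $j\alpha$. Over all steps it is multiplied by at least $b!\,\alpha^b$.
\end{proof}

The functions in the next lemma are gradients of the normalized quadratic form of a graph. The lemma verifies for this form the low complexity gradient condition of Chatterjee and Dembo \cite{cd}. The proof is the standard sampling argument of Maurey.

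\begin{lmm}\label{net}
Let a graph on $n$ vertices have maximum degree at most $\Delta$, where $\Delta\ge36$. For a set $U$ of vertices, let $f_U(v):=|N(v)\cap U|/\Delta$. There is a family of at most $e^{h(3\Delta^{-1/2})n}$ functions with values in $[0,1]$ such that every $f_U$ is within $\ell^1$ distance $3n\Delta^{-1/4}$ of one of them.
\end{lmm}
\begin{proof}
Form $U'$ by keeping each element of $U$ independently with probability $\Delta^{-1/2}$. The variable $|N(v)\cap U'|/\sqrt\Delta$ has mean $f_U(v)$ and variance at most $\Delta^{-1/2}$. Let $f'(v)$ be its minimum with $1$. By Markov's inequality, with positive probability we have both $\|f'-f_U\|_1\le3n\Delta^{-1/4}$ and $|U'|\le3n\Delta^{-1/2}$. Take the functions $f'$ given by all sets $U'$ that obey this size bound.
\end{proof}

In the following lemma, $\bar f$ is the average of $f$ over its domain.

\begin{lmm}\label{match}
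For all $\ep,\eta\in(0,1)$ there is $\gamma=\gamma(\ep,\eta)>0$ such that the following holds for all large $m$. Let $|X|=|Y|=m$ and $d\in[\ep,1]$. Suppose that $\Gamma\subseteq X\times Y$ satisfies
\begin{equation}\label{lowerdense}
|\Gamma\cap(X'\times Y')|\ge d|X'||Y'|-\gamma m^2\quad\text{for all }X'\subseteq X,\ Y'\subseteq Y\,.
\end{equation}
Let $\mathcal T$ be a set of at most $e^{\gamma m}$ pairs of functions $f:X\to[0,1]$, $g:Y\to[0,1]$. Then at least $m!\,d^me^{-\eta m}$ bijections $\pi:X\to Y$ satisfy
\begin{itemize}
\item[(i)] $(u,\pi(u))\in\Gamma$ for all but at most $\eta m$ elements $u$, and
\item[(ii)] $\sum_uf(u)g(\pi(u))\le m\bar f\bar g+\eta m$ for all $(f,g)\in\mathcal T$.
\end{itemize}
\end{lmm}
\begin{proof}
Put $\zeta:=\eta/8$, $\xi':=\zeta^2/4$ and $\xi:=\ep\zeta^2\xi'$. By Szemer\'edi's regularity lemma \cite{sz}, there are partitions $(X_i)$ of $X$ and $(Y_j)$ of $Y$, with at most $K=K(\xi)$ parts each, such that
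\[
\sum_{i,j}\ \max_{X'\subseteq X_i,\,Y'\subseteq Y_j}\bigl||\Gamma\cap(X'\times Y')|-d_{ij}|X'||Y'|\bigr|\le\frac{\xi m^2}{2}\,,
\]
where $d_{ij}$ is the density of $\Gamma$ in $X_i\times Y_j$. Let $\gamma:=\min\{\xi/(2K^2),\zeta^4/16\}$.

Let $\omega$ equal $\min\{1,d/d_{ij}\}$ on $\Gamma\cap(X_i\times Y_j)$, and let it vanish off $\Gamma$. The sum of $\omega$ over any rectangle is within $\xi m^2/2$ of the sum of the step function $\min\{d,d_{ij}\}$. By \eqref{lowerdense}, $(d-d_{ij})|X_i||Y_j|\le\gamma m^2$ for all $i$ and $j$. Therefore
\begin{equation}\label{model}
\Bigl|\sum_{u,x}(\omega(u,x)-d)f(u)g(x)\Bigr|\le\xi m^2
\end{equation}
for all indicator functions $f$ and $g$. By bilinearity, this holds for all $f$ and $g$ with values in $[0,1]$.

Let $k_0:=\lceil\zeta m\rceil$. For $k=m,m-1,\dots,k_0+1$, when $k$ elements are unmatched on each side, match a pair $(u,x)$ of unmatched elements chosen with probability proportional to $\omega$. By \eqref{model}, the total weight of the available pairs lies between $dk^2(1-\xi')$ and $dk^2(1+\xi')$.

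Fix $(f,g)\in\mathcal T$, and let $\bar f_k$ and $\bar g_k$ be the averages over the unmatched elements. By \eqref{model}, the conditional means of $f(u)g(x)$, $f(u)$ and $g(x)$ are within $4\xi'=\zeta^2$ of $\bar f_k\bar g_k$, $\bar f_k$ and $\bar g_k$, respectively. The increment
\[
\bar f_{k-1}-\bar f_k=\frac{\bar f_k-f(u)}{k-1}
\]
thus has absolute value at most $1/(\zeta m)$ and conditional mean at most $\zeta/m$. The same holds for $g$. By Azuma's inequality, outside an event of probability at most $3me^{-\zeta^4m/8}$, we have $\bar f_k\le\bar f+2\zeta$ and $\bar g_k\le\bar g+2\zeta$ for all $k$, and the sum of the terms $f(u)g(x)$ exceeds the sum of their conditional means by at most $\zeta m$. In that case the sum is at most $m\bar f\bar g+6\zeta m$. For large $m$, this bound holds for all of $\mathcal T$ with probability at least $1/2$. As $k_0\le2\zeta m$, every completion of the matching to a bijection then satisfies (i) and (ii).

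Since $\omega\le1$, each sequence of choices has probability at most $\prod_{k>k_0}(dk^2(1-\xi'))^{-1}$. The number of successful sequences is therefore at least
\[
\tfrac12(m!/k_0!)^2d^m(1-\xi')^m\,.
\]
Each sequence has $k_0!$ completions, and each bijection arises from at most $m!/k_0!$ sequences. We obtain at least $\frac12m!\,d^m(1-\xi')^m\ge m!\,d^me^{-\eta m}$ bijections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Assume that $\ep<1$, and put $\alpha:=\ep^3/20$. Choose $\kappa>0$ with $6\kappa\le\alpha$ and $h(3\kappa)+3\kappa\log(1/\alpha)\le\ep/2$. Choose an integer $T$ with $(16e/(\kappa T))^\kappa\le\ep/10$. Finally, working downwards from $\eta_T:=\kappa/2$, choose $0<\eta_1\le\dots\le\eta_T$ with $8T^2\eta_{t-1}\le\gamma(\ep,\eta_t)$ for $t\ge2$. All these constants are now fixed, and $o(\cdot)$ refers to $\min(\Delta_1,\Delta_2)\to\infty$. Note that $n\to\infty$ and $\Delta_1=o(n)$.

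\emph{Step 1: Batches.} Let $m:=\lfloor n/T\rfloor$, and choose disjoint $m$-sets $X_1,\dots,X_T\subseteq V(G)$ uniformly at random. Call a vertex \emph{atypical} if it lies in none of them, or has more than $\Delta_1/T+\Delta_1^{2/3}$ neighbours in one of them. By Chebyshev's inequality, the expected number of atypical vertices is at most $T+Tn\Delta_1^{-1/3}$. So at least half of all choices have $o(n)$ atypical vertices. Fix one such choice.

In the same way, at least half of all choices of disjoint $m$-sets $Y_1,\dots,Y_T\subseteq V(H)$ have $o(n)$ atypical sites, where $\Delta_2$ replaces $\Delta_1$. Consider any of these choices; we will sum over them at the end. Let $G'$ and $H'$ be obtained by deleting all edges at atypical vertices and sites.

For a bijection $\pi:X_t\to Y_t$ and sets $U\subseteq V(G)$, $Y\subseteq V(H)$, let
\[
L_t(U,Y):=\sum_{v\in X_t}|N_{G'}(v)\cap U|\,|N_{H'}(\pi(v))\cap Y|=cn\sum_{v\in X_t}f_U(v)g_Y(\pi(v))\,.
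\]
Here $f_U$ and $g_Y$ are the functions of Lemma \ref{net} for $G'$ and $H'$. Let $\mathcal T$ be the product of the two families given by that lemma, restricted to $X_t$ and $Y_t$. Then $|\mathcal T|=e^{o(m)}$.

Each vertex of $G'$ has at most $(1+o(1))\Delta_1/T$ neighbours in $X_t$, so the average of $f_U$ over $X_t$ is at most $|U|/n+o(1)$. Likewise, the average of $g_Y$ over $Y_t$ is at most $|Y|/n+o(1)$. Hence property (ii) of Lemma \ref{match}, with $\eta=\eta_t$, implies that
\begin{equation}\label{links}
L_t(U,Y)\le\frac cT|U||Y|+\frac{2\eta_tn^2}{T}\quad\text{for all }U\text{ and }Y\,.
\end{equation}

\emph{Step 2: Matching a batch.} Suppose that $\pi$ has been defined on $X_1,\dots,X_{t-1}$, and that \eqref{links} holds for each of these batches. Let $\Gamma_t$ be the set of $(u,x)\in X_t\times Y_t$ for which no $v$ in an earlier batch has both $uv\in E(G')$ and $x\pi(v)\in E(H')$. Summing \eqref{links} over the earlier batches and using $n\le2Tm$, we see that $\Gamma_t$ satisfies \eqref{lowerdense} with $\gamma=\gamma(\ep,\eta_t)$ and
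\[
d=d_t:=1-\frac{c(t-1)}T\ge\ep\,.
\]
Lemma \ref{match} gives at least $m!\,d_t^me^{-\eta_tm}\ge m!\,(\ep/e)^m$ bijections $X_t\to Y_t$ that satisfy (i) and \eqref{links}.

Let $k:=\lceil\kappa m\rceil$. Discard the bijections that send $k$ disjoint edges of $G'[X_t]$ to edges of $H'[Y_t]$. Since $e(G'[X_t])\le m\Delta_1/T$ and $e(H'[Y_t])\le m\Delta_2/T$, their number is at most
\[
\frac{e(G'[X_t])^k}{k!}\bigl(2e(H'[Y_t])\bigr)^k(m-2k)!\le m!\,\frac{(16m/T)^k}{k!}\le m!\Bigl(\frac{\ep}{10}\Bigr)^m.
\]
So at least half of the bijections remain, and we may continue with any of them.

After the last batch, extend $\pi$ to the fewer than $T$ leftover vertices in a fixed way. Let $\mathcal P$ be the set of bijections obtained from all admissible choices of $(Y_t)$. There are at least $n!/(2\,T!\,m!^T)$ such choices, and different choices give different bijections. Therefore
\begin{equation}\label{count}
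\begin{split}
\frac1n\log\frac{|\mathcal P|}{n!}&\ge\frac1T\sum_{t=1}^T\log d_t-\eta_T-o(1)\\
&\ge\int_0^1\log(1-ct)\,dt-\eta_T-o(1)\,.
\end{split}
\end{equation}

\emph{Step 3: Robustness.} Take $\pi\in\mathcal P$. Delete the atypical vertices, the vertices sent to atypical sites, and the vertices $u\in X_t$ with $(u,\pi(u))\notin\Gamma_t$. In each batch, also delete the vertices of a maximal matching among the edges of $G'[X_t]$ that are sent to edges of $H'$. At most $o(n)+\eta_Tn+2\kappa n\le3\kappa n$ vertices are deleted, and what remains is a partial packing $\varphi$. We claim that $\varphi$ is $(2,\alpha)$-robust.

Let $(\psi,u,x)$ be as in the definition. Let $U_1$ be the set of $u_1\in\dom\psi$ such that $\psi(u_1)$ is open for $u$. Let $U_2$ be the set of $u_2\in\dom\psi$ for which $x$ is open. Each of these conditions excludes at most $\Delta_1\Delta_2\le(1-\ep)n$ vertices, so $|U_1|,|U_2|\ge\ep n/2$. A pair $(u_1,u_2)\in U_1\times U_2$ is a $2$-chain provided that $\psi(u_2)$ is open for $u_1$, and $u,u_1,u_2$ are distinct and pairwise nonadjacent.

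The second requirement excludes $o(n^2)$ pairs. So does the requirement that $u_1$ and $\psi(u_2)$ be typical. If $\psi(u_2)$ is not open for $u_1$, then some $v\in\dom\psi$ has $u_1v\in E(G)$ and $\psi(u_2)\psi(v)\in E(H)$. At most $2\alpha n$ vertices $v$ lie outside $\dom\varphi$ or have been moved, and each accounts for at most $\Delta_1\Delta_2\le n$ pairs. Every other typical pair that fails is counted by $\sum_tL_t(U_1,\psi(U_2))$. By \eqref{links}, the number of $2$-chains is at least
\[
(1-c)|U_1||U_2|-(2\eta_T+2\alpha+o(1))n^2\ge\Bigl(\frac{\ep^3}4-4\alpha\Bigr)n^2=\alpha n^2\,.
\]
This proves the claim. The theorem follows from \eqref{count} and Lemma \ref{complete}, applied with $3\kappa$ in place of $\kappa$.
\end{proof}

\section{Proof of Theorem \ref{bounded}}
We may assume that $\Delta\ge1$, $\beta>0$ and $\ep<1$. In this section $C$ denotes any constant that depends only on $\Delta$ and $\ep$. Let $\rho>0$ be sufficiently small in terms of $\Delta$ and $\ep$, and put $\alpha:=\rho(\ep/2)^{\Delta+1}/4$. Choose $\kappa\in(0,\alpha/2]$ with $h(\kappa)+\kappa\log(1/\alpha)\le\rho$, and put $\theta:=(\ep/4)^{1/\kappa}$. The notation $o(\cdot)$ refers to $n\to\infty$ with all constants fixed.

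Call two sites \emph{compatible} if they do not form an edge of $H$. For any $\Delta+1$ sites, at least $\ep n$ sites are compatible with all of them.

We first set aside an absorbing structure, following the method of R\"odl, Ruci\'nski and Szemer\'edi \cite{rrs}. Greedily choose a set $A$ of $\lceil\rho n\rceil$ vertices of $G$ whose closed neighbourhoods are disjoint. Let $R$ be the union of these closed neighbourhoods, so that $|R|\le C\rho n\le\ep n/2$.

\begin{lmm}\label{absorb}
For large $n$, there are at least $\frac12(\ep n/2)^{|R|}$ partial packings $\varphi_0$ with domain $R$ such that every partial packing that extends $\varphi_0$ is $(1,\alpha)$-robust.
\end{lmm}
\begin{proof}
For each $v\in A$ in turn, place $v$ and then its neighbours, each on a uniformly random site that is unused and open for it. There are always at least $\ep n/2$ choices, so no outcome $\varphi_0$ has probability greater than $(\ep n/2)^{-|R|}$.

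Given a site $x$ and a set $\Sigma$ of at most $\Delta$ sites, call $v\in A$ an \emph{absorber} for $(x,\Sigma)$ if $\varphi_0(v)$ is compatible with all of $\Sigma$, and $x$ is compatible with the images of all neighbours of $v$. When $v$ is placed, none of its neighbours has been placed. So each step imposes compatibility with at most $\Delta+1$ sites, and $v$ becomes an absorber with conditional probability at least $(\ep/2)^{\Delta+1}$. There are at most $(n+1)^{\Delta+1}$ pairs $(x,\Sigma)$. By Chernoff's inequality, with probability at least $1/2$ each of them has at least $2\alpha n$ absorbers.

Take such a $\varphi_0$, an extension $\varphi$, and a triple $(\psi,u,x)$ as in the definition of robustness. Let $\Sigma:=\psi(N_G(u)\cap\dom\psi)$. For at least $\alpha n$ absorbers $v$, the map $\psi$ agrees with $\varphi_0$ on the closed neighbourhood of $v$. Since $u\notin R$, no such $v$ is adjacent to $u$. Hence each of them is a $1$-chain.
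\end{proof}

Fix $\varphi_0$ as in the lemma. Let $G^*:=G-R$, with vertex set $V^*$ and degrees $d_u$. Let $Y$ be the set of unused sites, and let $N:=|Y|=|V^*|$. For $u\in V^*$, let $L_u\subseteq Y$ be the set of unused sites that are open for $u$ under $\varphi_0$. Let $\partial$ be the set of vertices of $V^*$ with a neighbour in $R$. Then $|\partial|\le C\rho n$, and $L_u=Y$ for $u\notin\partial$.

Let $\chi_u$ equal $1$ on $L_u$ and $\theta$ on $Y\setminus L_u$. For a symmetric function $W:Y\times Y\to[\theta,1]$, define
\[
Z(W):=\ee\prod_{u\in V^*}\chi_u(\pi(u))\prod_{uv\in E(G^*)}W(\pi(u),\pi(v))\,,
\]
where $\pi:V^*\to Y$ is a uniformly random bijection.

\begin{lmm}\label{cut}
Let $W_0,W_1:Y\times Y\to[\theta,1]$ be symmetric, and suppose that
\begin{equation}\label{cutnorm}
\Bigl|\sum_{x,y}(W_1-W_0)(x,y)f(x)g(y)\Bigr|\le\gamma N^2\quad\text{for all }f,g:Y\to[0,1]\,.
\end{equation}
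Then $|\log Z(W_1)-\log Z(W_0)|\le C\theta^{-4\Delta-5}(\gamma N+1)$.
\end{lmm}
\begin{proof}
Put $J:=W_1-W_0$ and $W_s:=W_0+sJ$. For an edge $uv$, let $F_{uv}(\pi)$ be the product in the definition of $Z(W_s)$, with the factor of $uv$ omitted. Then
\begin{equation}\label{deriv}
\frac{d}{ds}Z(W_s)=\sum_{uv\in E(G^*)}\ee\bigl[J(\pi(u),\pi(v))F_{uv}(\pi)\bigr]\,.
\end{equation}
Fix $uv$ and write $F=F_{uv}$. Let $u'$ and $v'$ be uniform in $V^*$, independent of each other and of $\pi$. Then $\pi':=\pi\circ(u\,u')\circ(v\,v')$ is again a uniformly random bijection. Given $\pi$, define
\[
f(u'):=\frac{F(\pi\circ(u\,u'))}{F(\pi)}\,,\qquad g(v'):=\frac{F(\pi\circ(v\,v'))}{F(\pi)}\,.
\]
Each vertex occurs in at most $\Delta+1$ factors. So $f$ and $g$ are at most $\theta^{-2\Delta-2}$, and $F(\pi')\le\theta^{-4\Delta-4}F(\pi)$.

Except with probability $C/N$, the vertices $u,v,u',v'$ are distinct and $uv$ is the only edge among them. In that case no factor of $F$ involves both $\{u,u'\}$ and $\{v,v'\}$, so
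\[
J(\pi'(u),\pi'(v))F(\pi')=F(\pi)\,J(\pi(u'),\pi(v'))f(u')g(v')\,.
\]
Average over $u'$ and $v'$, and apply \eqref{cutnorm}. The term of $uv$ in \eqref{deriv} is then at most $\theta^{-4\Delta-4}(\gamma+C/N)\,\ee F(\pi)$ in absolute value. Since $\ee F(\pi)\le Z(W_s)/\theta$, the lemma follows by summing over the edges and integrating over $s\in[0,1]$.
\end{proof}

From now on, let $W_1$ equal $\theta$ on the edges of $H$ and $1$ on all other pairs in $Y\times Y$.

\begin{lmm}\label{soft}
For large $n$, $\log Z(W_1)\ge n\Phi(\Delta,\beta)-C\rho n$.
\end{lmm}
\begin{proof}
Let $\gamma:=\rho\,\theta^{4\Delta+5}$. By the weak regularity lemma of Frieze and Kannan \cite{fk}, there is a partition $(Y_i)_{i\in S}$ of $Y$ into at most $K=K(\gamma)$ nonempty classes such that \eqref{cutnorm} holds when $W_0$ is the average of $W_1$ over each block $Y_i\times Y_j$. By Lemma \ref{cut}, it suffices to prove the bound for $Z(W_0)$.

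Regard $W_0$ as a function on $S\times S$, and put $\mu(i):=|Y_i|/N$. Then $\av{W_0(i,\cdot)}\ge1-\beta'$, where $\beta':=\beta n/N\le\beta+C\rho$. As $\rho$ is small, $(\Delta+1)\beta'\le1-3\ep/4$.

We next choose lists. For $u\in\partial$, let
\[
I_u:=\{i\in S:|L_u\cap Y_i|\ge\ep|Y_i|/4\}\,,\qquad\ell_u:=1_{I_u}\,.
\]
The vertex $u$ has at most $\Delta-d_u$ neighbours in $R$, so
\[
z_u=\mu(I_u)\ge1-(\Delta-d_u)\beta'-\frac\ep4\ge(d_u+1)\beta'+\frac\ep2\,.
\]
Let $r:=N^{-1}\sum_{u\in\partial}\ell_u/z_u$. Then $0\le r\le C\rho\le\ep/8$ and $\av r=|\partial|/N$. For $u\notin\partial$, let $\ell_u:=1-r$. Its mass $z_u=1-|\partial|/N$ is also at least $(d_u+1)\beta'+\ep/2$. These lists are chosen so that
\begin{equation}\label{loads}
\sum_{u\in V^*}p_u(i)=|Y_i|\,,\qquad\sum_{u\in\partial}p_u(i)=r(i)|Y_i|\,.
\end{equation}
Apply Theorem \ref{spin} to $G^*$, $W_0$, $\beta'$ and these lists. Every logarithm in $\Theta$ has its argument in $[\ep/2,1]$. The contribution of a vertex $u\notin\partial$ can only decrease if $d_u$ is replaced by $\Delta$, and it is then within $C\rho$ of $\Phi(\Delta,\beta)$. Since $\Phi\le0$, it follows that
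\[
0\ge\Theta\ge n\Phi(\Delta,\beta)-C\rho n\ge-Cn\,.
\]

Let $\mathcal B$ be the set of $\sigma$ such that $\sigma_u\in I_u$ for all $u\in\partial$, and such that for each $i$ the numbers of vertices with spin $i$ in $V^*$ and in $\partial$ are within $N^{2/3}$ of the values in \eqref{loads}. By (a), (c) and Chebyshev's inequality, $Q(\mathcal B)=1-o(1)$. Apply Jensen's inequality separately on $\mathcal B$ and on its complement, whose $w$-weight is at most one. With (b), this gives
\[
\Theta\le Q(\mathcal B)\log\sum_{\sigma\in\mathcal B}w(\sigma)+\log2\,.
\]
Hence $\sum_{\sigma\in\mathcal B}w(\sigma)\ge e^{\Theta-o(n)}$.

For each $\sigma\in\mathcal B$, change at most $KN^{2/3}$ spins to obtain a configuration $\sigma'$ in which each spin $i$ occurs exactly $|Y_i|$ times. The map $\sigma\mapsto\sigma'$ is at most $e^{o(n)}$-to-one. Let $\mathcal E(\sigma')$ be the event that $\pi(u)\in Y_{\sigma'_u}$ for all $u$. Its probability is $\prod_i|Y_i|!/N!$, which is at least $\prod_u\mu(\sigma'_u)$. Using $\mu\ge1/N$, $W_0\ge\theta$ and $\ell_u\le1$, we get
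\[
\pp(\mathcal E(\sigma'))\prod_{uv\in E(G^*)}W_0(\sigma'_u,\sigma'_v)\ge w(\sigma)e^{-o(n)}\,.
\]

It remains to account for the factors $\chi_u$. After ignoring $o(n)$ vertices of $\partial$, we may assume that the rest satisfy $\sigma'_u\in I_u$, and that at most $r(i)|Y_i|\le\ep|Y_i|/8$ of them have spin $i$. Condition on $\mathcal E(\sigma')$, and reveal their images one by one. Each lands in its set $L_u$ with conditional probability at least $\ep/8$. So the conditional mean of $\prod_u\chi_u(\pi(u))$ is at least $(\ep/8)^{|\partial|}\theta^{o(n)}$. Summing over the disjoint events $\mathcal E(\sigma')$ gives $\log Z(W_0)\ge\Theta-C\rho n-o(n)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
For a bijection $\pi:V^*\to Y$, a \emph{violation} is an edge of $G^*$ that is sent to an edge of $H$, or a vertex $u$ with $\pi(u)\notin L_u$. Let $\nu(\pi)$ be the number of violations. Then
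\[
Z(W_1)=\ee\,\theta^{\nu(\pi)}\le\pp(\nu(\pi)\le\kappa n)+(\ep/4)^n\,.
\]
Since $\Phi(\Delta,\beta)\ge\log\ep$, Lemma \ref{soft} gives $Z(W_1)\ge(\ep/2)^n$. Thus $\pp(\nu(\pi)\le\kappa n)\ge Z(W_1)/2$.

Let $\mathcal P$ be the set of all bijections $\varphi_0\cup\pi$ with $\varphi_0$ as in Lemma \ref{absorb} and $\nu(\pi)\le\kappa n$. Since $n^{|R|}N!\ge n!$, we have
\[
|\mathcal P|\ge\tfrac14(\ep n/2)^{|R|}N!\,e^{n\Phi(\Delta,\beta)-C\rho n}\ge n!\,e^{n\Phi(\Delta,\beta)-C\rho n}\,,
\]
with a larger constant $C$ on the right. Deleting one vertex of $V^*$ for each violation leaves a partial packing that extends $\varphi_0$, and is therefore $(1,\alpha)$-robust. By Lemma \ref{complete}, there are at least $|\mathcal P|e^{-\rho n}$ packings. Taking $\rho$ small enough completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{last}
\begin{proof}[Proof of the lower bound]
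Fix $\ep'\in(0,\ep)$. If $\Delta_1\ge1$ and $c=\Delta_1\Delta_2/n$, then $\Phi(\Delta_1,\Delta_2/n)$ is the average of $\log(1-ct)$ over $t=0,1/\Delta_1,\dots,1$. Since $c\le1-\ep$, it differs from $\int_0^1\log(1-ct)\,dt$ by $O_\ep(1/\Delta_1)$. By Theorem \ref{large}, there is $D$ such that \eqref{mainbd} holds with error at most $\ep'$ whenever $\Delta_1\ge D$. For each of the finitely many values $\Delta_1<D$, Theorem \ref{bounded} gives the same conclusion for large $n$.
\end{proof}

\begin{proof}[Proof of sharpness]
Let $r:=\Delta_1+1$ and $q:=\lceil n/(\Delta_2+1)\rceil$. Let $G$ consist of $\lfloor n/r\rfloor$ disjoint copies of $K_r$ and fewer than $r\le\sqrt n$ isolated vertices. Let $H$ consist of $q$ disjoint cliques $Y_1,\dots,Y_q$ whose sizes are as equal as possible. If $\Delta_2$ stays bounded, then $\Phi(\Delta_1,\Delta_2/n)=o(1)$ and there is nothing to prove. Passing to subsequences, we may therefore assume that $\Delta_2\to\infty$, so that $q=o(n)$.

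Colour the vertices of $G$ independently, using colour $i$ with probability $|Y_i|/n$. By Maclaurin's inequality, a given copy of $K_r$ receives distinct colours with probability at most $\prod_{j<r}(1-j/q)$. Now $P(G,H)$ is the conditional probability that every copy does so, given that each colour $i$ is used exactly $|Y_i|$ times. This vector of counts is the most likely one among $\binom{n+q-1}{q-1}=e^{o(n)}$ possibilities. Since $r/q\le1-\ep$, we obtain
\[
\frac1n\log P(G,H)\le\Phi(\Delta_1,1/q)+o(1)\,.
\]
If $\Delta_2=o(n)$, or if $\Delta_2+1$ divides $n$, then $1/q=(1+o(1))\Delta_2/n$. The right-hand side is then $\Phi(\Delta_1,\Delta_2/n)+o(1)$.
\end{proof}

\end{document}
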